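\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\rN}{\mathrm N}
\newcommand{\sB}{\mathsf B}
\newcommand{\sI}{\mathsf I}
\newcommand{\se}{\mathsf e}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Poisson spacings]{Poisson spacings for rectangular billiards and flat tori}
\author{Claude}
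\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of a topologically generic rectangle or flat
two-torus have Poisson local statistics, and in particular exponentially
distributed spacings, along a sequence of energies tending to infinity.
For rectangles this holds under an explicit Diophantine condition.
\end{abstract}

\maketitle

\section*{Introduction}

Let $0<\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of a plane
rectangle, or the nonzero Laplace eigenvalues of a flat two-torus, with each pair
of eigenfunctions $e^{\pm2\pi i\langle v,x\rangle}$ counted once. Scale them so
that $\lambda_i\sim i$, and consider the point process
$$
\Xi_T:=\sum_i\delta_{\lambda_i-t},\qquad t\text{ uniformly distributed in }[0,T].
$$
The Berry--Tabor conjecture \cite{BT} predicts that, for typical shapes, $\Xi_T$
converges in law to the Poisson process of intensity one. In particular, the
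spacings should obey the exponential law
\begin{equation}
\label{eqn:gaps}
\frac1T\,\#\{i\,|\,\lambda_i\le T,\ \lambda_{i+1}-\lambda_i>s\}\longrightarrow e^{-s},
\qquad s>0.
\end{equation}
We say that the spectrum is {\em Poisson along a subsequence} if both assertions
hold as $T$ runs through some sequence tending to infinity.

Progress on this problem has concerned correlations of low order; see
\cite{Marklof} for a survey. Sarnak \cite{Sarnak} proved that the pair correlation
is Poisson for almost every flat torus. Eskin, Margulis and Mozes \cite{EMM}
proved this under a Diophantine condition, and Aistleitner, Blomer and
Radziwi\l\l\ \cite{ABR} treated the triple correlation on average. Finitely many
correlations do not determine the spacings. The full Poisson law was obtained by
Sinai \cite{Sinai} and Major \cite{Major} for lattice points near rough random
curves, and by Rudnick, Sarnak and Zaharescu \cite{RSZ} for $\alpha n^2$ modulo
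one, along a subsequence, for suitable well approximable $\alpha$. To our
knowledge, no rectangle or flat two-torus was known to satisfy \eqref{eqn:gaps}
along any sequence of energies. We show that a generic one does.

\begin{theo}
\label{thm:rect}
Let $\alpha>0$ be irrational. Assume that for every $A$ there are infinitely many
fractions $a/c$ with
\begin{equation}
\label{eqn:dioph}
|\alpha-a/c|<\exp(-c^A).
\end{equation}
Then the spectrum of the rectangle with sides $1$ and $\sqrt\alpha$ is Poisson
along a subsequence.
\end{theo}

These $\alpha$ form a dense $G_\delta$ set. An example is $\alpha=\sum_j1/t_j$,
where $t_1=2$ and $t_{j+1}=2^{2^{t_j}}$.

\begin{theo}
\label{thm:tori}
The flat two-tori whose spectrum is Poisson along a subsequence contain a dense
$G_\delta$ subset of the space of all flat two-tori.
\end{theo}

Subsequences cannot be avoided here: as Sarnak observed \cite{Sarnak}, the
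statistics of a topologically generic torus degenerate along other sequences of
energies (see Remark~\ref{rem:sharp}). Thus the theorems establish the
Berry--Tabor law in the form in which it can hold generically in the sense of
Baire. The conjecture for Lebesgue almost every shape is not settled by our method.

The proof takes place near an integral quadratic form $F$. Under a perturbation of
size $\epsilon$, the lattice points on the circle $F=n$ give rise to a band of
eigenvalues of width about $\epsilon n$. At energy $X$, a typical lattice point
lies on a circle with about $(\log X)^{\log2}$ points. We choose $X$ so that
$\epsilon X$ is slightly larger than this. Then many sparse bands overlap, and we
have to show that they are independent. The large prime factors of several
neighbouring integers are beyond control. However, these primes only rotate the
configurations formed by the smaller ones, and the Littlewood--Offord lemma gives
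an estimate strong enough to hold for all rotations at once.

Modelling the points of one circle by signed sums of independent angles is an
established idea. Erd\H os and Hall \cite{EH} studied the angular distribution of
these points, and Kurlberg and Lester \cite{KL} proved that their spacings on a
typical circle are Poisson. Random signed sums in groups go back to Erd\H os and
R\'enyi \cite{ER}.

\

\noindent
{\bf Organization of the paper.}
Section~\ref{sect:background} fixes notation and recalls estimates for primes.
In Section~\ref{sect:regular} we single out the circles that carry almost all
lattice points. Section~\ref{sect:signed} contains the large deviation bound for
signed sums, from which the independence of circles (Theorem~\ref{thm:indep})
follows in Section~\ref{sect:indep}. The two theorems above are proved in
Section~\ref{sect:count}.

\section{Arithmetic background}
\label{sect:background}

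We work with a sequence of data $(F,X,\eta,\varphi)$. Limits refer to this
sequence, and estimates are asserted for all but finitely many of its terms. Here
$X,\eta>0$, $\varphi\in\R$, and
$$
F=ax^2+bxy+cy^2,\qquad D:=4ac-b^2,
$$
is a positive definite integral form with $a,|b|,c\le D$. Reduced forms and
diagonal forms satisfy this. Put $L:=\log X$ and $\ell:=\log L$. We assume that
\begin{equation}
\label{eqn:hyp}
X\to\infty,\qquad\eta\to0,\qquad\log(D\ell)=o(\eta^2\ell),
\end{equation}
and we set
$$
H:=L^{\log2+\eta},\quad\epsilon:=H/X,\quad\rho:=2\pi/\sqrt D,\quad
y:=\exp(L^{\eta^2}),\quad z:=X^{1/\ell^2}.
$$
We write $U\lesssim V$ if $|U|\le(D\ell)^{O(1)}V$. By \eqref{eqn:hyp}, such a
factor is $L^{o(\eta^2)}$, and $\eta^2\ell\to\infty$.

Let $\cO$ be the ring of integers of $\Q(\sqrt{-D})\subset\mathbb C$. We identify
$\Z^2$ with
$$
\Lambda:=\Z a+\Z\,\tfrac12(b+\sqrt{-D})\subset\cO,
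$$
so that $F(w)=|w|^2/a$. Then $\sqrt{-D}\,\Lambda\subset\Lambda$, and
$M\cO\subset\Lambda$ for $M:=aD\ge3$. For $w\ne0$ put
\begin{equation}
\label{eqn:Q}
\theta(w):=\frac{\arg w-\varphi}{2\pi}\in\T=\R/\Z,\qquad
Q(w):=F(w)\bigl(1+\epsilon\cos4\pi\theta(w)\bigr).
\end{equation}
The function $Q$ is a positive definite quadratic form, and we shall study its
values on $\Lambda$. For $n\ge1$, let
$$
\mu_n:=\sum_{w\in\Lambda,\ F(w)=n}\delta_{\theta(w)},\qquad r(n):=\mu_n(\T).
$$
Counting lattice points in a sector gives, for arcs $I\subset\T$ and $x\ge1$,
\begin{equation}
\label{eqn:gauss}
\sum_{n\le x}\mu_n(I)-\rho|I|x\lesssim\sqrt x.
\end{equation}

Let $R(m)$ be the number of ideals of $\cO$ of norm $m$. There are at most six
units, so $r(n)\le6R(an)$. We use two standard bounds. If $g$ is multiplicative and
$0\le g(p^k)\ll(3/2)^k$, then \cite[Theorem 01]{HT}
\begin{equation}
\label{eqn:mean}
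\sum_{m\le x}g(m)\ll\frac x{\log2x}\exp\Bigl(\sum_{p\le x}\frac{g(p)}p\Bigr).
\end{equation}
The bound $L(\sigma,\chi)\ll\log D$, for $\sigma>1$ and the quadratic character
$\chi$ of the field, gives
\begin{equation}
\label{eqn:primes}
\sum_{p\le x}\frac{R(p)}p\le\log\log3x+O(\log D).
\end{equation}

Let $h\lesssim1$ be the number of ray classes modulo $M$, and fix an integral
ideal $\fc_C$ in each class $C$. Every $\fa\in C$ can be written as
$\gamma_\fa\fc_C$ with $\gamma_\fa\equiv1$ modulo $M$, in the multiplicative
sense. Since $M\ge3$, the element $\gamma_\fa$ is unique. Put
$\vartheta(\fa):=\arg(\gamma_\fa)/2\pi\in\T$.

\begin{lem}
\label{lem:sector}
Fix $A>0$. For every class $C$, every arc $I$ with $|I|\ge L^{-A}$, and every
$x\ge y$,
$$
\sum_{\substack{\rN\fp\le x,\ \fp\in C\\ \vartheta(\fp)\in I}}\log\rN\fp
\le c_0\frac{|I|x}h,\qquad
\sum_{\substack{y<\rN\fp\le z,\ \fp\in C\\ \vartheta(\fp)\in I}}\frac1{\rN\fp}
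\le c_0\frac{|I|\ell}h,
$$
where $c_0$ is an absolute constant.
\end{lem}

\begin{proof}
Majorize $1_I$ by a trigonometric polynomial of degree $O(L^A)$ with coefficients
$O(|I|)$. We have
$$
1_C(\fa)e^{2\pi ik\vartheta(\fa)}=\frac1h\sum_\psi\overline{\psi(\fc_C)}\,\psi(\fa),
$$
where $\psi$ runs over the $h$ Hecke characters modulo $M$ of frequency $k$. The
trivial character contributes $O(|I|x/h)$. For nontrivial $\psi$ of analytic
conductor at most $q$, the prime number theorem \cite[Theorem 5.13 and \S5.10]{IK}
gives
$$
\sum_{\rN\fp\le x}\psi(\fp)\log\rN\fp\ll
x^\beta+x\,(\log qx)^4\exp\Bigl(\frac{-c_1\log x}{\sqrt{\log x}+\log q}\Bigr),
$$
with absolute constants. The exceptional zero $\beta$ occurs only for real $\psi$,
and then $1-\beta\ge D^{-O(1)}$ by \cite{Stark}. Here $\log q\ll\ell$, while
$\log x\ge L^{\eta^2}$ exceeds every fixed power of $D\ell$. So this sum is
$O(xe^{-\ell^2})$, which proves the first bound. The second follows by partial
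summation.
\end{proof}

\section{Regular circles}
\label{sect:regular}

For an ideal $\fa$, let $\Omega(\fa)$ be the number of its prime factors, with
multiplicity, and let $\mathrm{sm}(\fa)$ be the norm of the part of $\fa$ composed
of primes of norm at most $y$. Both depend only on $\rN\fa$, and we also regard
them as functions of the norm. Let $d(n)$ be the product of the split primes in
$(y,z]$ which divide $n$ exactly once. Note that $d(an)=d(n)$.

\begin{defn}
An integer $n\le2X$ is {\em regular} if
\begin{itemize}
\item[(a)] $r(n)\ge L^{\log2-\eta}$;
\item[(b)] $\Omega(an)\le(1+\eta)\ell$;
\item[(c)] $R(an/d(n))\le L^\eta$;
\item[(d)] $\log\mathrm{sm}(an)\le L^{2\eta^2}$.
\end{itemize}
We put $r^*(n):=r(n)$ for regular $n$, and $r^*(n):=0$ otherwise.
\end{defn}

Since $1-\log2>0.3$, condition (b) gives
\begin{equation}
\label{eqn:small}
r^*(n)\le6\cdot2^{(1+\eta)\ell},\qquad 2^{(1+\eta)\ell}\le HL^{-0.3\eta}.
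\end{equation}

\begin{lem}
\label{lem:most}
We have $\sum_{n\le2X}(r(n)-r^*(n))=o(\rho X)$.
\end{lem}

\begin{proof}
Let $m$ run over the integers up to $2aX$. By \eqref{eqn:mean} and
\eqref{eqn:primes},
$$
\sum R(m)^{1-\eta}\lesssim XL^{2^{-\eta}-1},\qquad
\sum R(m)(1+\eta)^{\Omega(m)}\lesssim XL^{\eta},
$$
$$
\sum R(m)R(m/d(m))\lesssim XL^{\eta^2}.
$$
Since $\sum_{m\le x}R(m)\lesssim x$, summing over prime power divisors also gives
$\sum R(m)\log\mathrm{sm}(m)\lesssim X\log y$. Now apply Markov's inequality, using
$2^{-\eta}\le1-\eta\log2+\eta^2/4$ and $(1+\eta)\log(1+\eta)\ge\eta+\eta^2/3$.
The sums of $r(n)$ over the $n$ violating (a), (b), (c), (d) are respectively
$$
\lesssim XL^{-3\eta^2/4},\quad XL^{-\eta^2/3},\quad XL^{\eta^2-\eta},\quad XL^{-\eta^2}.
$$
Each is $o(\rho X)$ by \eqref{eqn:hyp}.
\end{proof}

Let $\cD$ be the set of products of $m$ distinct split primes in $(y,z]$, with
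$\ell/2\le m\le(1+\eta)\ell$. For $d\in\cD$ and a ray class $C$, put
$$
\nu_{d,C}:=\sum_{\fd\in C,\ \rN\fd=d}\delta_{\vartheta(\fd)}.
$$

\begin{lem}
\label{lem:pieces}
If $n$ is regular, then $d=d(n)$ lies in $\cD$, and $\mu_n$ is a sum of at most
$L^{2\eta}$ translates of measures $\nu_{d,C}$.
\end{lem}

\begin{proof}
Let $w\in\cO$ have norm $an$. Write $(w)=\fd\fb$ with $\rN\fd=d$; this is unique
because $d$ is prime to $an/d$. If $\fd\in C$, then $w=\gamma_\fd w_0$, where $w_0$
generates $\fc_C\fb$. Conversely, any such triple $(C,\fb,w_0)$ and any $\fd\in C$
of norm $d$ give an element $w\in\cO$ of norm $an$. Since $w-w_0\in M\cO$, we have
$w\in\Lambda$ if and only if $w_0\in\Lambda$. So each triple with $w_0\in\Lambda$
contributes a translate of $\nu_{d,C}$. By (c), there are at most
$6hL^\eta\le L^{2\eta}$ triples. If $d$ has $m$ prime factors, then
$r(n)\le2^mL^{2\eta}$, and the bounds on $m$ follow from (a) and (b).
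\end{proof}

Put $\Delta:=L^{\eta/10}/H$. The weight $2^{-\Omega}$ in the next proof is the
usual device for counting close divisors; see \cite{HT}.

\begin{lem}[Close pairs]
\label{lem:close}
The number of pairs $w\ne w'$ in $\Lambda$ such that $F(w)=F(w')$ is regular and
$\theta(w),\theta(w')$ are at distance at most $\Delta$ is $o(\rho X)$.
\end{lem}

\begin{proof}
The element $\zeta=w'/w$ has norm one, so it generates $\bar\fb/\fb$ for an
integral ideal $\fb$ prime to $\bar\fb$, and $\fb$ divides $w$. Let $\mathcal B$ be
the set of ideals $\fb$ that occur. We claim that, for $x\ge1$,
\begin{equation}
\label{eqn:claim}
S(x):=\sum_{\fb\in\mathcal B,\ x/2<\rN\fb\le x}2^{-\Omega(\fb)}
\lesssim L^{\eta^2}\Delta\,x\,(\log2x)^{-1/2}.
\end{equation}

By Hilbert's Theorem 90, $\zeta=\beta/\bar\beta$, where $\beta=s+t\sqrt{-D}$ with
coprime integers $s,t$. The ideal $(\beta,\bar\beta)$ contains $2\sqrt{-D}$, so
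$|\beta|^2\le4D\,\rN\fb$. Also $0<|t|\ll\Delta|s|$. Hence $S(x)\lesssim\Delta x$,
which proves \eqref{eqn:claim} for $x\le4\exp(2L^{2\eta^2})$.

For larger $x$, conditions (b) and (d) imply
$$
\sum_{\fp\mid\fb,\ \rN\fp>y}\log\rN\fp\ge\frac{\log x}{4\ell}.
$$
Write $\fb=\fp\fb'$, and fix $\fb'$ and the class $C$ of $\fp$. Then
$\zeta=\zeta_0\bar\gamma_\fp/\gamma_\fp$, where $\zeta_0$ generates
$\overline{\fc_C\fb'}/\fc_C\fb'$. This confines $\vartheta(\fp)$ to twelve arcs of
length $\Delta$. By Lemma~\ref{lem:sector} and \eqref{eqn:primes},
$$
S(x)\ll\frac{\ell\,\Delta x}{\log x}\sum_{\rN\fb'\le x}\frac{2^{-\Omega(\fb')}}{\rN\fb'}
\lesssim\Delta x(\log x)^{-1/2}.
$$
This proves the claim.

Write $(w)=\fa\fb$. The ideals $\fa,\fb$ determine $(w,w')$ up to units. By
\eqref{eqn:mean}, $\sum_{\rN\fa\le x}2^{-\Omega(\fa)}\lesssim x(\log2x)^{-1/2}$.
Split $\rN\fb$ into dyadic ranges and use
$\sum_{0<i<k}i^{-1/2}(k-i)^{-1/2}\ll1$. By (b) and \eqref{eqn:small}, the number
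of pairs is
$$
\ll2^{(1+\eta)\ell}\sum_{\fb\in\mathcal B,\ \rN(\fa\fb)\le2aX}2^{-\Omega(\fa\fb)}
\lesssim2^{(1+\eta)\ell}L^{\eta^2}\Delta X\le XL^{\eta^2-0.2\eta}.
$$
\end{proof}

\begin{lem}[Short intervals]
\label{lem:short}
Let $U/H$ be a fixed number in $(0,1]$. Then
$$
\frac1X\int_0^X\Bigl|\sum_{t<n\le t+U}r^*(n)-\rho U\Bigr|^2\dd t=o(\rho^2H^2).
$$
\end{lem}

\begin{proof}
Put $X':=X+U$. For $0\le V\le U$, let $N(V)$ count the pairs $w,w'\in\Lambda$ with
$$
F(w)+F(w')\le2X',\qquad0<|F(w)-F(w')|\le V.
$$
We shall prove that, uniformly in $V$,
\begin{equation}
\label{eqn:pairs}
N(V)\le2\rho^2VX+o(\rho^2HX).
\end{equation}
This suffices. Indeed, the mean of the short sum is $(1+o(1))\rho U$, by
\eqref{eqn:gauss} and Lemma~\ref{lem:most}. By \eqref{eqn:small} and
\eqref{eqn:pairs}, its mean square is at most
$$
\frac UX\sum_nr^*(n)^2+\frac1X\int_0^UN(V)\dd V\le(1+o(1))\rho^2U^2.
$$

Use the Euclidean structure $\|w\|^2=F(w)$. Then $\Lambda$ has covolume $\pi/\rho$,
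and scalar products of its vectors lie in $\frac12\Z$. Put $x=w-w'$ and
$u=w+w'\in x+2\Lambda$. The conditions become
$$
\|x\|^2+\|u\|^2\le4X',\qquad0<|\langle x,u\rangle|\le V.
$$
If $x_0\in\Lambda$ is primitive and $v\in\Lambda$ is orthogonal to it, then
$\sqrt{-D}\,v\in\Z x_0$. So lattice points on a line orthogonal to $x_0$ are at
least $\|x_0\|/\sqrt D$ apart. For $x=gx_0$ with $g\ge1$, the possible $u$ lie on
$O(H/g)$ such lines, and their number is therefore
\begin{equation}
\label{eqn:crude}
\lesssim H\sqrt X/\|x\|.
\end{equation}
In particular, the $x$ with $\|x\|<\sqrt XH^{-1/16}$ contribute
$\lesssim XH^{15/16}$.

For the other $x$, let $\Lambda_x\subset\R^2$ be the image of $\Lambda$ under
$$
u\mapsto\bigl(\langle x,u\rangle/H,\ \det(x,u)/X\bigr).
$$
Suppose that $\Lambda_x$ has a nonzero vector shorter than $H^{-3/4}$. Then
$|\langle x,u_0\rangle|\le H^{1/4}$ for some primitive $u_0\in\Lambda$ with
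$\|u_0\|\le\sqrt XH^{-1/2}$. Each $u_0$ accounts for
$\lesssim H^{1/4}\sqrt X/\|u_0\|$ vectors $x$. So there are $\lesssim XH^{-1/4}$
such $x$, and by \eqref{eqn:crude} they contribute $\lesssim XH^{13/16}$.

In the remaining case $\Lambda_x$ has a basis of vectors of length
$\lesssim H^{-1/4}$, since its covolume is $\pi\|x\|^2/(\rho HX)\lesssim H^{-1}$.
The image of $u$ lies in a coset of $2\Lambda_x$ and in a rectangle with the
bounded sides $2V/H$ and $2\|x\|\sqrt{4X'-\|x\|^2}/X$. Comparing with the area, we
see that the number of $u$ is at most
$$
\frac{\rho V}\pi\,\frac{\sqrt{4X'-\|x\|^2}}{\|x\|},
$$
up to an error $\lesssim H^{7/8}$. Summing over $x$ with \eqref{eqn:gauss}, we
obtain the main term
$$
\frac{\rho^2V}{\pi^2}\int_0^{2\sqrt{X'}}2\pi\sqrt{4X'-s^2}\dd s=2\rho^2VX'.
$$
All errors are $\lesssim XH^{15/16}$, which proves \eqref{eqn:pairs}.
\end{proof}

\section{Signed sums of angles}
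\label{sect:signed}

We begin with independent angles. What matters in the following lemma is that the
exponential rate in $m$ improves without bound as $q$ grows.

\begin{lem}
\label{lem:cube}
Let $\omega$ be uniformly distributed in $\T^m$. Fix $S\subset\{\pm1\}^m$ and
points $\phi_\sigma\in\T$, and put
$\nu:=\sum_{\sigma\in S}\delta_{\phi_\sigma+\sigma\cdot\omega}$.
\begin{enumerate}
\item If $\Phi:\T\to[-1,1]$ is measurable with mean zero and $q\ge2$ is even, then
$$
\mathbb E\,\bigl(2^{-m}\nu(\Phi)\bigr)^q\le2^{2^q}q^{-m/2}.
$$
\item For an arc $I$ and $j\ge1$, we have $\mathbb P(\nu(I)\ge2^j)\le(2^m|I|)^j$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand the moment as a sum over $q\times m$ matrices with rows
$\sigma_1,\ldots,\sigma_q\in S$. Suppose that some $\sigma_i$ is not in the real
span of the other rows. Choose $v\in\R^m$ orthogonal to the other rows with
$\sigma_i\cdot v=1$. Replacing $\omega$ by $\omega+tv$ and averaging over
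$t\in[0,1]$ shows that the term vanishes.

Otherwise every row occurs in some linear relation, so there is one relation in
which all rows occur. The columns then lie in a hyperplane of $\R^q$ whose equation
has no zero coefficient. By Erd\H os' form of the Littlewood--Offord lemma
\cite{Erdos}, such a hyperplane contains at most $\binom q{q/2}\le2^qq^{-1/2}$ sign
vectors. There are at most $2^{2^q}$ possibilities for this set of vectors. Each
term is at most one in absolute value, and (1) follows.

A subspace of dimension $j-1$ contains at most $2^{j-1}$ sign vectors. So if
$\nu(I)\ge2^j$, then $\phi_\sigma+\sigma\cdot\omega\in I$ for $j$ linearly
independent vectors $\sigma$. For each choice of them this has probability $|I|^j$.
\end{proof}

\begin{prop}
\label{prop:rare}
Fix $A,A'>0$. There is $\kappa>0$ with the following properties.
\begin{enumerate}
\item Let $\Phi:\T\to[-1,1]$ have mean zero and Lipschitz constant at most
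$L^{A'}$. Call $d\in\cD$ {\em bad for $\Phi$} if $|\nu_{d,C}(\Phi)|>HL^{-\kappa}$
for some $C$. Then the sum of $1/d$ over such $d$ is at most $L^{-A}$.
\item Call $d\in\cD$ {\em crowded} if some $\nu_{d,C}$ gives mass greater than
$L^\eta$ to an arc of length $1/H$. Then the sum of $1/d$ over such $d$ is at most
$L^{-A}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $d=\rN(\fp_1\cdots\fp_m)$. The ideals of norm $d$ are the products
$\fd_\sigma$, $\sigma\in\{\pm1\}^m$, in which $\sigma_i$ selects $\fp_i$ or
$\bar\fp_i$. Let $C_i$ be the class of $\fp_i$, and let $\fc_\sigma$ be the
corresponding product of the $\fc_{C_i}$ and their conjugates. Since $M$ is
rational, $\fd_\sigma$ and $\fc_\sigma$ lie in the same class, and
$$
\vartheta(\fd_\sigma)=\vartheta(\fc_\sigma)+\sum_i\sigma_i\vartheta(\fp_i).
$$
Hence, once $C,C_1,\ldots,C_m$ are fixed, $\nu_{d,C}$ is a measure $\nu$ as in
Lemma~\ref{lem:cube}, evaluated at $\omega=(\vartheta(\fp_i))_i$. By
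\eqref{eqn:small}, $2^m\le HL^{-0.3\eta}$.

Divide $\T^m$ into cubes of side $\xi:=1/\lceil L^{A'+2}\rceil$. Within a cube,
each atom of $\nu$ moves by at most $m\xi\le1/H$, and $\nu(\Phi)$ varies by at most
one. Take $\kappa=1/q$ with $q$ even. If a cube contains the point $\omega$ of a
bad $d$, then for some $C$ we have $|\nu(\Phi)|\ge2^mL^{-\kappa}$ on the whole
cube. As $m\ge\ell/2$, such cubes have total volume at most
$$
v_1:=h\,2^{2^q}L^{1-(\log q)/4},
$$
for each choice of $C_1,\ldots,C_m$. If a cube contains the point of a crowded $d$,
then one of $O(H)$ fixed arcs of length $4/H$ has $\nu$-mass greater than $L^\eta$
on the whole cube. With $j=\lfloor\eta\ell\rfloor$, such cubes have total volume at
most
$$
v_2:=O\bigl(hH(4L^{-0.3\eta})^j\bigr).
$$
This is smaller than every fixed power of $1/L$, because $\eta^2\ell\to\infty$.

By Lemma~\ref{lem:sector}, the sum of $1/\rN(\fp_1\cdots\fp_m)$ over the tuples in
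given classes and in a given cube is at most $(c_0\ell\xi/h)^m$. Sum over classes,
cubes and $m$, noting that each $d$ occurs at least $m!$ times. The two sums in
question are at most
$$
v_i\sum_m\frac{(c_0\ell)^m}{m!}\le v_iL^{c_0},\qquad i=1,2.
$$
It remains to choose $q$ large in terms of $A$.
\end{proof}

\section{Independence of circles}
\label{sect:indep}

Fix Lipschitz functions $\chi:\T\to[0,1]$ and $f:\R\to[0,1]$, where $\chi$ vanishes
near $\frac14\Z$ and $f$ has compact support. Fix also $0<\delta<1$. Implied
constants may now depend on these choices. Put $\sI:=\int\chi\cdot\int f$ and
$$
g_{u,t}(\theta):=\chi(\theta)f\bigl(\rho(u\cos4\pi\theta-t)\bigr),
\qquad\delta H/2\le u\le2H,\quad t\in\R.
$$
This function has Lipschitz constant $O(H)$ in $(\theta,u,t)$. Its support in
$\theta$ is covered by $\lesssim1$ arcs of length $1/H$, since $\chi$ vanishes near
the critical points of the cosine. If $F(w)=n$, then
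$$
x_w(t):=\chi(\theta(w))f\bigl(\rho(Q(w)-t)\bigr)=g_{\epsilon n,t-n}(\theta(w)).
$$
Define
$$
Y_n(t):=\sum_{F(w)=n}x_w(t),\quad Y'_n(t):=\sum_{F(w)=n}x_w(t)^2,\quad
E_n(t):=r(n)\int_\T g_{\epsilon n,t-n}.
$$

Cut $[\delta X,X]$ into {\em blocks} $\sB=[t_0,t_0+H]$, ignoring the remainder. An
integer $n$ is {\em attached} to $\sB$ if it is regular and $|n-t_0|\le4H$. For
the other regular $n$, the three functions above vanish on $\sB$. We say that a
property holds for {\em almost all} blocks if it fails for $o(X/H)$ of them.

\begin{lem}
\label{lem:mean}
For almost all blocks $\sB$, at most $L^{3\eta}$ integers are attached to $\sB$,
and, uniformly for $t\in\sB$,
$$
\sum_{n\text{ attached}}E_n(t)=\sI+o(1),\qquad\max_{n\text{ attached}}E_n(t)=o(1).
$$
\end{lem}

\begin{proof}
For an interval $I\subset\R$, the number $U\sum_{n\in I}r^*(n)$ lies between the
integrals of $\sum_{t<n\le t+U}r^*(n)$ over $I$ shortened and lengthened by $U$ at
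both ends. Let $U/H\to0$ slowly in Lemma~\ref{lem:short}. By Markov's inequality,
for almost all blocks
\begin{equation}
\label{eqn:flat}
\sum_{n\in I}r^*(n)=\rho|I|+o(\rho H)
\end{equation}
uniformly for $I\subset[t_0-4H,t_0+4H]$. Together with (a), this bounds the number
of attached integers.

The image of $\chi\dd\theta$ under $\theta\mapsto\cos4\pi\theta$ has a Lipschitz
density $W$ supported in $(-1,1)$. Since $\rho H\to\infty$, a change of variables
gives
$$
E_n(t)=\frac{r(n)}{\rho\epsilon t}
\Bigl(W\Bigl(\frac{t-n}{\epsilon t}\Bigr)\int f+o(1)\Bigr).
$$
Here $\delta H\le\epsilon t\le H$. The two assertions now follow from
\eqref{eqn:flat} and \eqref{eqn:small}.
\end{proof}

\begin{thm}[Independence]
\label{thm:indep}
Fix $k\ge0$. There is $\kappa>0$ such that the following holds for almost all
blocks $\sB$. Let $n_0,\ldots,n_k$ be attached to $\sB$, with $n_i\ne n_0$ for
$i\ge1$, and let $Z_i\in\{Y_{n_i},Y'_{n_i},E_{n_i}\}$. Then
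$$
\Bigl|\int_\sB(Y_{n_0}-E_{n_0})\,Z_1\cdots Z_k\dd t\Bigr|\le HL^{-\kappa}.
$$
\end{thm}

\begin{proof}
By Proposition~\ref{prop:rare}(2), there are $O(XL^{-2})$ regular $n$ with $d(n)$
crowded. Each is attached to $O(1)$ blocks, and $H\le L$. So we may assume that
none of the $d_i:=d(n_i)$ is crowded.

By Lemma~\ref{lem:pieces}, $Z_i(t_0+t)$ is a sum of at most $L^{2\eta}$ functions
of the form
$$
z_i(t)=\int_\T g_{u_i,t-v_i}(\theta+\phi_i)^{e_i}\dd\nu_i(\theta).
$$
Here $\delta H/2\le u_i\le2H$, $|v_i|\le4H$, $\phi_i\in\T$, $e_i\in\{1,2\}$, and
$\nu_i$ is either some $\nu_{d_i,C}$ or the uniform measure of the same mass. Since
$d_i$ is not crowded, $0\le z_i\le L^{2\eta}$ for all values of these parameters.
Decomposing $\mu_{n_0}$ in the same way, we write our integral as a sum of at most
$L^{2(k+1)\eta}$ terms $\nu_{d_0,C}(\Psi-\int\Psi)$, where
$$
\Psi(\theta)=\int_0^Hg_{u_0,t-v_0}(\theta+\phi_0)\,z_1(t)\cdots z_k(t)\dd t.
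$$
We have $0\le\Psi\ll\rho^{-1}L^{2k\eta}$. Hence
$\Phi:=L^{-(2k+1)\eta}(\Psi-\int\Psi)$ takes values in $[-1,1]$.

Given $d_1,\ldots,d_k$, the function $\Phi$ is determined by one of at most
$(4h)^k$ discrete choices and by the $3(k+1)$ real parameters $u_i,v_i,\phi_i$. It
has Lipschitz constant $L^{O_k(1)}$ in these parameters and in $\theta$. Restricting
the parameters to a grid, we obtain a set $\mathcal F(d_1,\ldots,d_k)$ of at most
$L^{O_k(1)}$ such functions which approximates all of them uniformly to within
$1/L$. This set does not depend on $\sB$, on $d_0$, or on the other prime factors
of the $n_i$.

Apply Proposition~\ref{prop:rare}(1) with a large $A$. If $d_0$ is bad for no
member of $\mathcal F(d_1,\ldots,d_k)$, then the integral is at most
$HL^{-\kappa+O_k(\eta)}$ in absolute value. Since $\eta\to0$, this is the required
bound with $\kappa/2$ in place of $\kappa$.

It remains to count the other tuples $(n_0,\ldots,n_k)$. Fix the differences
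$n_i-n_0$, in one of $O(H^k)$ ways. If $n_i=n_j$, then $d_i=d_j$. If $n_i\ne n_j$,
then $d_i$ and $d_j$ are coprime, because their prime factors exceed $y>8H$. Let
$d'$ be the least common multiple of $d_1,\ldots,d_k$. It is prime to $d_0$, and
$d_0d'\le z^{2(k+1)\ell}\le X$. The conditions $d_i\mid n_i$ therefore leave
$O(X/(d_0d'))$ values of $n_0$. For fixed $d_1,\ldots,d_k$, the sum of $1/d_0$ over
the $d_0$ that are bad for some member of $\mathcal F(d_1,\ldots,d_k)$ is at most
$L^{O_k(1)-A}$. Finally $\sum_{d\in\cD}1/d\ll L$, so summing $1/d'$ costs $O(L^k)$.
Thus there are at most $XL^{O_k(1)-A}$ exceptional tuples, with an exponent
$O_k(1)$ independent of $A$. For large $A$ they affect $o(X/H)$ blocks.
\end{proof}

\section{Counting eigenvalues}
\label{sect:count}

For tori we must exclude one more source of coincidences. Call the sequence of
angles $\varphi$ {\em admissible} if there are $o(\rho X)$ pairs $w,w'\in\Lambda$
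such that $F(w)=F(w')$ is regular and $\theta(w)+\theta(w')$ is within $\Delta$ of
$\frac12$. Regularity does not depend on $\varphi$, so the average of this number
over $\varphi$ is $2\Delta\sum_nr^*(n)^2$. By \eqref{eqn:small}, this is
$O(\rho XL^{-0.2\eta})$. Hence admissible angles exist for any $(F,X,\eta)$
satisfying \eqref{eqn:hyp}.

\begin{thm}
\label{thm:poisson}
Assume \eqref{eqn:hyp}. Let $J=(0,\frac14)$, or let $J=[0,\frac12)$ and let
$\varphi$ be admissible. For $t$ uniformly distributed in $[0,X]$, the point
process
$$
\sum_{w\in\Lambda\setminus\{0\},\ \theta(w)\in J}\delta_{\rho(Q(w)-t)}
$$
converges in law to the Poisson process of intensity $|J|$.
\end{thm}

\begin{proof}
Take $\chi$, $f$, $\delta$ as in Section~\ref{sect:indep}, with $\chi$ supported
in $J$. We show that
\begin{equation}
\label{eqn:gen}
\frac1X\int_0^X\prod_w(1-x_w(t))\dd t\longrightarrow e^{-\sI}.
\end{equation}
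By \eqref{eqn:gauss}, replacing $\chi$ by $1_J$ changes the left side by
$O(\int(1_J-\chi))+o(1)$. So \eqref{eqn:gen} gives the convergence of the Laplace
functionals, and hence the theorem.

By Lemma~\ref{lem:most}, we may drop from the product all $w$ for which $F(w)$ is
not regular. On a block, what remains is $\prod_n(1-V_n)$, where $n$ runs over the
attached integers and
$$
V_n:=1-\prod_{F(w)=n}(1-x_w)\in[0,1].
$$
We have
$$
0\le Y_n-V_n\le P_n:=\tfrac12(Y_n^2-Y'_n)
=\tfrac12\sum_{\substack{F(w)=F(w')=n\\ w\ne w'}}x_wx_{w'}.
$$
If a term $x_wx_{w'}$ is nonzero somewhere on a block, then
$$
|\cos4\pi\theta(w)-\cos4\pi\theta(w')|\ll1/(\rho H).
$$
So $\theta(w')$ is within $\Delta$ of $\theta(w)$ or of $\frac12-\theta(w)$. The
second case cannot occur if $J=(0,\frac14)$. Each term has integral $O(1/\rho)$. By
Lemma~\ref{lem:close} and admissibility, almost all blocks satisfy
\begin{equation}
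\label{eqn:P}
\int_\sB\sum_nP_n\dd t=o(H).
\end{equation}

Fix $k\ge1$. Let $\se_k$ denote the $k$-th elementary symmetric function of a
family indexed by the attached integers, and let $\se_k^{(n)}$ be the same function
with the index $n$ omitted. Then
\begin{equation}
\label{eqn:diff}
0\le\se_k(Y)-\se_k(V)\le\sum_nP_n\,\se_{k-1}^{(n)}(Y).
\end{equation}
On almost all blocks, $\se_k(Y)$ has $L^{O_k(\eta)}$ terms. In each of them
Theorem~\ref{thm:indep} lets us replace the factors $Y_n$ by $E_n$, one at a time.
The total error is $HL^{-\kappa+O_k(\eta)}=o(H)$. By Lemma~\ref{lem:mean},
$$
\frac1H\int_\sB\se_k(Y)\dd t=\frac1H\int_\sB\se_k(E)\dd t+o(1)=\frac{\sI^k}{k!}+o(1).
$$
In the same way we may replace $\se_{k-1}^{(n)}(Y)$ by the bounded function
$\se_{k-1}^{(n)}(E)$ in the integral of the right side of \eqref{eqn:diff}. That
integral is then $o(H)$ by \eqref{eqn:P}. Thus, on almost all blocks, the mean of
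$\se_k(V)$ is $\sI^k/k!+o(1)$.

By the Bonferroni inequalities, $\prod_n(1-V_n)$ lies between any two consecutive
partial sums of $\sum_k(-1)^k\se_k(V)$. We sum over the blocks, and then let the
length of the partial sums tend to infinity and $\delta$ tend to zero. Since the
product lies in $[0,1]$, this proves \eqref{eqn:gen}.
\end{proof}

\begin{lem}
\label{lem:gaps}
If $\Xi_T$ converges in law to the Poisson process of intensity one along a
sequence $T\to\infty$, then \eqref{eqn:gaps} holds along this sequence.
\end{lem}

\begin{proof}
Let $g$ run over the lengths of the intervals into which the $\lambda_i$ cut
$[0,T]$. Then
$$
\frac1T\sum_g\max(g-s,0)=\mathbb P\bigl(\Xi_T([0,s])=0\bigr)+O(s/T)\longrightarrow e^{-s}.
$$
The left side is convex in $s$, so its right derivative tends to $-e^{-s}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
The eigenvalues are proportional to $\alpha x^2+y^2$, for integers $x,y\ge1$.
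Choose fractions $a/c$ satisfying \eqref{eqn:dioph} with $A,c\to\infty$. Put
$$
F=ax^2+cy^2,\qquad\beta=c\alpha/a,\qquad\epsilon=|\beta-1|/(\beta+1)>0.
$$
For $w=ax+y\sqrt{-ac}$ we have
$$
c(\alpha x^2+y^2)=F(w)(\beta\cos^2\arg w+\sin^2\arg w)=\tfrac12(\beta+1)Q(w),
$$
with $\varphi=0$ if $\beta>1$ and $\varphi=\pi/2$ otherwise. In both cases
$J=(0,\frac14)$ selects one open quadrant.

Let $\ell_0:=\log\log(1/\epsilon)$. Since $D=4ac\ll c^2$, we have
$\log D=o(\ell_0)$. Put $\eta:=(\log(D\ell_0)/\ell_0)^{1/3}$, and let $X$ be the
large solution of $\epsilon X=(\log X)^{\log2+\eta}$. Then $\ell\sim\ell_0$, so
\eqref{eqn:hyp} holds. The normalized eigenvalues are the numbers $\tau Q(w)$ with
$\theta(w)\in J$, where
$$
\tau=\rho\int_J\frac{\mathrm d\theta}{1+\epsilon\cos4\pi\theta}=(1+o(1))\rho|J|.
$$
Theorem~\ref{thm:poisson} and Lemma~\ref{lem:gaps} give the assertion along the
sequence $T=\tau X$.
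\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Passing to dual lattices, we parametrize tori by positive definite binary forms up
to scaling. The eigenvalues are proportional to the values of the form on the
nonzero vectors of $\Z^2$, modulo sign. Fix a metric for convergence in law. Let
$\mathcal U_k$ be the set of forms for which, for some $T>k$, the law of $\Xi_T$ is
at distance less than $1/k$ from the Poisson law. For fixed $T$ this law depends
continuously on the form, so $\mathcal U_k$ is open.

Let $F$ be a fixed integral form, which we may assume to be reduced. Let
$X\to\infty$, take $\eta=\ell^{-1/3}$, and choose $\varphi$ admissible. The forms
$Q$ of \eqref{eqn:Q} tend to $F$. By Theorem~\ref{thm:poisson} with
$J=[0,\frac12)$, rescaled as in the previous proof, they eventually lie in
$\mathcal U_k$. Integral forms are dense up to scaling, so $\mathcal U_k$ is dense.
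Baire's theorem and Lemma~\ref{lem:gaps} complete the proof.
\end{proof}

\begin{rem}
\label{rem:sharp}
In the proof of Theorem~\ref{thm:rect}, consider instead the energy
$X_1=\epsilon^{-1/2}$. Every value $Q(w)\le X_1$ is within $2\epsilon^{1/2}$ of an
integer represented by $F$. By \eqref{eqn:mean}, applied to the indicator function
of norms of ideals, there are $\lesssim X_1L^{-1/2}$ such integers, which is
$o(\rho X_1)$. So along these energies the spacing distribution tends to the point
mass at zero. In particular, no rectangle in Theorem~\ref{thm:rect} satisfies
\eqref{eqn:gaps} along the full sequence of energies.
\end{rem}

\end{document}
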